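# Tarski's finite basis problem for quasi-identities is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm decides whether a finite algebra has a finite basis of quasi-identities. The problem is Σ⁰₂-hard, even for algebras with one binary operation. The same holds for finite Hilbert-style axiomatizability of the logic of a finite matrix with one binary connective. As a consequence, the finite algebras with a finite basis of *identities* do not form a recursively enumerable set.

## 1. Introduction

A *quasi-identity* is a universally quantified implication from finitely many equations to an equation. A finite algebra A is *finitely q-based* if the quasivariety Q(A) = ISP(A) is defined by finitely many quasi-identities. Ježek, Maróti and McKenzie [7] state the *finite quasi-equational base problem* as follows:

> Is it decidable for a finite algebra if it is finitely q-based?

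**Previous results.** For identities this is Tarski's finite basis problem. McKenzie [11] reduced the halting problem to it, which gives Σ⁰₁-hardness. Willard [19] and Moore [12] gave other proofs, and Ham and Jackson [5] proved a finite model theoretic variant.

For quasi-identities, finite basis theorems under congruence conditions are due to Pigozzi [15], to Maróti and McKenzie [8], and to Dziobiak, Maróti, McKenzie and Nurakunov [4]. The problem is decidable for groups [14]. Jackson [6] showed that, in each fixed signature, it is equivalent to Tarski's problem for the finite members of a certain finitely based variety. To my knowledge, the general problem has remained open.

There is a parallel question in logic. A *matrix* ⟨G, D⟩ is an algebra G with a subset D. It defines Γ ⊨ φ to mean that every valuation sending Γ into D sends φ into D. Every two-element matrix has a finite complete Hilbert calculus [16], while some three-element matrices have none [20].

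**New results.** A *groupoid* is an algebra with one binary operation. The *flat extension* ♭G of a groupoid G adds an absorbing element 0 and two operations:

- x ∧ y is x if x = y, and 0 otherwise;
- x ▷ y is y if x ≠ 0, and 0 otherwise.

**Theorem 1.** From an index of a recursively enumerable set W one can compute a finite groupoid G and a subset D ⊆ G for which the following are equivalent.

- (a) W is finite.
- (b) G is finitely q-based.
- (c) The finite members of Q(G) are exactly the finite models of some finite set of quasi-identities.
- (d) The consequence relation of ⟨G, D⟩ has a complete calculus with finitely many axioms and rules.
- (e) ♭G has a finite basis of identities.

The logic of ⟨G, D⟩ is always algebraizable.

Finiteness of W is Σ⁰₂-complete. So each of (b)–(e) is Σ⁰₂-hard, and is neither recursively enumerable nor co-recursively enumerable. Part (b) answers the question above. Part (e) strengthens McKenzie's theorem, and the proof does not use that theorem.

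Property (c) is Σ⁰₂-*complete*. It says "there is a finite set Σ such that, for every finite B, B ⊨ Σ iff B ∈ Q(G)", and the final condition is decidable. I do not determine the exact degree of (b), (d) or (e).

**Method.** The final reductions use the constant-free product representation in Rivieccio's study of bilattice logics [17]. There, an interlaced pre-bilattice is a product of two factors that interpret the same symbols differently. An interlaced bilattice is the twisted square of its set of fixed points of negation, and the equation φ ≈ ¬φ defines an algebraizable logic.

Our algebra is also a product, M × S, whose factors give different meanings to one symbol. The factor S forbids directed paths between two constants. This normally costs one axiom for each path length. The factor M uses a path as the tape of a Turing machine. If the machine accepts, its output lets a single axiom refute the path one edge at a time. Only the rejected lengths then need axioms of their own.

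The product and twist representations then remove the sorts and turn equations into formulas. General versions of these two devices appear in [1] and [13]. Using one coordinate of a direct power for each tape cell is an idea of McKenzie [10]. He also proved a reduction to groupoids for identities [9].

**Conventions.** Signatures are finite, and all sorts of a many-sorted algebra are nonempty. We use these standard facts for a finite algebra A.

- B ∈ Q(A) iff homomorphisms B → A separate any two distinct elements of the same sort.
- Q(A) is defined by the quasi-identities true in A. By compactness, A is finitely q-based iff Q(A) is defined by one first-order sentence.
- Being finitely q-based is invariant under term equivalence.

## 2. Checking a computation cell by cell

Let E = {00, 01, 11}, viewed as a set of directed edges on {0,1} with source map s and target map t. Fix n ≥ 1 and write [n] = {1, …, n}.

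For 0 ≤ j ≤ n define $v_j\in\{0,1\}^n$ by $v_j(i)=1$ iff i ≤ j. For j ∈ [n] let $\varepsilon_j\in E^n$ have source $v_{j-1}$ and target $v_j$. Thus $\varepsilon_j(i)$ is 00, 01 or 11 according as j < i, j = i or j > i.

A *checker* 𝒞 is a complete deterministic finite automaton over an alphabet Δ × E. An *n-program* is a finite sequence $(c_1,j_1),\dots,(c_m,j_m)$ in Δ × [n]. It is *unanimous* if 𝒞 accepts

$$(c_1,\varepsilon_{j_1}(i))\cdots(c_m,\varepsilon_{j_m}(i))$$

for every i ∈ [n]. Let N(𝒞) be the set of n ≥ 1 for which a unanimous n-program exists.

**Lemma 2.** From an index of W one can compute a checker 𝒞 such that N(𝒞) is cofinite iff W is finite.

*Proof.* Construct a deterministic Turing machine with tape cells 1, 2, … that starts at cell 1 of a blank tape and enumerates W without repetitions. We may arrange that it has a total transition function, moves by ±1 at each step, never leaves the tape, never writes a blank, and visits every cell.

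Add a bit to its state. A step that finds a new element of W sets the bit. Any other step that reads a blank clears it. All remaining steps leave it unchanged. Call a state *quiet* if its bit is clear. Let q(n) be the state in which the head first reaches cell n. Then q(n) is quiet for all but finitely many n iff W is finite.

Let Δ be the set of pairs (state, tape symbol). For $c_r=(q_r,a_r)$, write $q'_r,a'_r,d_r$ for the next state, the symbol written and the move. The checker accepts $(c_1,x_1)\cdots(c_m,x_m)$ iff m ≥ 1 and the following hold.

1. The state $q_1$ is initial, $q_{r+1}=q'_r$ for r < m, $q_m$ is quiet, and $a_m$ is blank.
2. We have $s(x_1)=0$ and $t(x_m)=1$. For r < m, we have $s(x_{r+1})=t(x_r)$ if $d_r=+1$, and $t(x_{r+1})=s(x_r)$ if $d_r=-1$.
3. If $x_r=01$, then $a_r=a'_p$ for the greatest p < r with $x_p=01$. If there is no such p, then $a_r$ is blank.

A finite automaton checks these conditions by remembering the previous letter and one tape symbol.

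Consider an n-program. The vectors $v_j$ are distinct, so condition 2 holds for all i iff $j_1=1$, $j_m=n$ and $j_{r+1}=j_r+d_r$ for r < m. Condition 3 at i says that all readings of cell i are correct. So a unanimous program is exactly the run of the machine up to its first arrival at cell n, provided that q(n) is quiet. Hence N(𝒞) = {n : q(n) is quiet}. ∎

## 3. The main construction

Fix a checker 𝒞. We use five sorts: vertices V, edges E, states Y, flagged vertices F, and truth values K. The *main operations* are constants α, ω of sort V, a constant ι of sort Y, and

$$s,t:E\to V,\qquad \delta_c:Y\times E\to Y\quad(c\in\Delta),$$

$$f:V\to F,\qquad g:Y\times V\to F,\qquad \pi:F\to V.$$

Define two algebras as follows.

| | M | S |
|---|---|---|
| V | {0,1} | {0,1}², with coordinates called *side* and *tag* |
| E | {00, 01, 11} | all (u,v) ∈ V² such that side(u) = 0 implies side(v) = 0 |
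| Y | the states of 𝒞 | one element |
| F | V × {0,1} | V × {0,1} |
| K | {0,1} | one element |
| α, ω | 0, 1 | (0,0), (1,0) |
| g(y,v) | (v,0) if y is accepting, (v,1) otherwise | (v, side(v)) |

In both algebras, s and t give the endpoints of an edge, f(v) = (v,0), and π(v,b) = v. In M, ι is the initial state, and $\delta_c(y,e)$ is the transition from y on the letter (c,e).

The signature also contains the Boolean operations on K, including 0 and 1. For each X ∈ {V,E,Y,F} and each $a\in M_X$, it contains a symbol $\chi_a:X\to K$. In M, K is the two-element Boolean algebra and $\chi_a$ is the indicator function of a. In S, the operations with values in Y or K are uniquely determined.

Put **A = M × S**. Let acc(y) be the term $\bigvee_q\chi_q(y)$, where q ranges over the accepting states.

### 3.1 Axioms

The notation "premises ⇒ ⊥" abbreviates five quasi-identities, one for each sort, with conclusion x = x′ in fresh variables.

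**(A1)** K is a Boolean algebra. For each X ∈ {V,E,Y,F}, the elements $\chi_a(x)$, $a\in M_X$, are pairwise disjoint and have join 1. For each main operation o, including the constants, and all $a_1,\dots,a_k$ in M of the appropriate sorts,

$$\chi_{a_1}(x_1)\wedge\dots\wedge\chi_{a_k}(x_k)\ \le\ \chi_{o^M(a_1,\dots,a_k)}\big(o(x_1,\dots,x_k)\big).$$

**(A2)** If $\chi_q(y)=\chi_q(y')$ for all $q\in M_Y$, then y = y′.

**(A3)** s(e) = s(e′) & t(e) = t(e′) ⇒ e = e′.

**(A4)** π(f(v)) = v = π(g(y,v)).

**(A5)** acc(y) = acc(y′) ⇒ g(y,v) = g(y′,v).

**(A6)** acc(y) = 1 ⇒ g(y,α) = f(α).

**(A7)** g(y,s(e)) = f(s(e)) ⇒ g(y,t(e)) = f(t(e)).

**(A8)** g(y,ω) = f(ω) ⇒ ⊥, and 0 = 1 ⇒ ⊥.

For each n ≥ 1 we also have a path axiom:

**(Pₙ)** $s(e_1)=\alpha\ \&\ t(e_1)=s(e_2)\ \&\cdots\&\ t(e_{n-1})=s(e_n)\ \&\ t(e_n)=\omega\ \Rightarrow\ \bot.$

The axiom (P₀) is α = ω ⇒ ⊥.

Axioms (A1)–(A7) hold in both M and S. For (A6) and (A7), note that g(y,v) = f(v) means "y is accepting" in M and "side(v) = 0" in S. The premise 0 = 1 is unsatisfiable in M. The other premise of (A8), and the premises of each (Pₙ), are unsatisfiable in S. So all the axioms hold in A.

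### 3.2 Homomorphisms to the two factors

**Lemma 3.** Let B satisfy (A1), and let U be an ultrafilter of $B_K$. There is a homomorphism $h_U:B\to M$ that restricts to the indicator function of U on $B_K$. The state $h_U(y)$ is accepting iff acc(y) ∈ U.

*Proof.* For x of a sort other than K, let $h_U(x)$ be the unique a with $\chi_a(x)\in U$. This map preserves the Boolean operations and each $\chi_a$ by definition. It preserves the main operations by the inequalities in (A1). It therefore preserves acc. ∎

For an algebra B, put

$$P=\{v\in B_V: g(y,v)=f(v)\text{ for some }y\in B_Y\}.$$

A set R of vertices is *closed* if s(e) ∈ R implies t(e) ∈ R. An element of $B_F$ is *free* if it is not a value of f or g.

**Lemma 4.** Let B satisfy (A4). Let R be a closed set that contains P ∪ {α} and omits ω. Choose a tag in {0,1} for each vertex, giving α and ω tag 0. Choose a flag in {0,1} for each free element. Then there is a homomorphism h: B → S such that:

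- h(v) has the chosen tag, and has side 0 iff v ∈ R;
- h(x) = (h(π(x)), flag(x)) for each free x.

*Proof.* Define h on vertices and free elements as stated. Put h(e) = (h(s(e)), h(t(e))). This is an edge of S because R is closed. Put

$$h(f(v))=(h(v),0),\qquad h(g(y,v))=(h(v),\operatorname{side}(h(v))).$$

By (A4), two of the elements f(v), g(y,v) can be equal only if they have the same vertex v. If f(v) = g(y,v), then v ∈ P ⊆ R, so the two prescriptions agree. Thus h is well defined.

By construction h preserves α, ω, s, t, f, g and π. All other operations take values in one-element sorts of S. ∎

### 3.3 When A is finitely q-based

**Proposition 5.** Suppose that n₀ ≥ 1 and N(𝒞) contains every n ≥ n₀. Then (A1)–(A8), together with (Pₙ) for 0 ≤ n < n₀, define Q(A).

*Proof.* Let B satisfy these axioms. We may assume that some sort of B has at least two elements. Then the premises of each of these axioms with conclusion ⊥ are unsatisfiable in B. In particular 0 ≠ 1 in $B_K$, so Lemma 3 gives a homomorphism B → M.

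*Step 1: there is a homomorphism B → S.* The set P is closed by (A7), and ω ∉ P by (A8).

Suppose that $e_1,\dots,e_n$ is a directed path from α to ω. By the path axioms, n ≥ n₀. Take a unanimous n-program $(c_1,j_1),\dots,(c_m,j_m)$, and compute in B:

$$y_0=\iota,\qquad y_r=\delta_{c_r}(y_{r-1},e_{j_r})\quad(1\le r\le m).$$

For any ultrafilter U, the map $h_U$ sends our path to a path from 0 to 1 in M. Such a path has the form 00, …, 00, 01, 11, …, 11. So there is an i ∈ [n] with $h_U(e_j)=\varepsilon_j(i)$ for all j. By unanimity, $h_U(y_m)$ is accepting.

Thus $\mathrm{acc}(y_m)$ belongs to every ultrafilter, so it equals 1. By (A6), α ∈ P. Since P is closed, ω ∈ P, a contradiction.

Let R consist of P and all vertices reachable from α, including α itself. This set is closed, and we have shown that it omits ω. So Lemma 4 applies.

*Step 2: separation.* There is a homomorphism to each factor, and any two such homomorphisms combine into one to A. It therefore suffices to separate distinct elements by a homomorphism to M or to S.

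- In sort K, use an ultrafilter.
- In sort Y, use (A2) and an ultrafilter.
- In sort V, the vertices α and ω receive different sides. Any other pair contains a vertex different from α and ω. Give that vertex tag 1 and all others tag 0.
- In sort E, use (A3) and the separation of vertices.

It remains to treat distinct x, x′ of sort F. If π(x) ≠ π(x′), separate these vertices. So assume π(x) = π(x′) = v. If one of x, x′ is free, we can choose flags in Lemma 4 that separate them. Up to symmetry, two cases remain.

*Case x = g(y,v) and x′ = g(y′,v).* By (A5), acc(y) ≠ acc(y′). So some $h_U$ makes exactly one of y, y′ accepting. It separates x from x′.

*Case x = f(v) and x′ = g(y,v).* If acc(y) ≠ 1, some $h_U$ makes y non-accepting, and it separates x from x′.

Suppose instead that acc(y) = 1. Then α ∈ P by (A6), so R = P. We claim that v ∉ P. Otherwise g(y′,v) = f(v) for some y′. Applying all the maps $h_U$ shows that acc(y′) = 1. Then (A5) gives x′ = g(y′,v) = x, a contradiction. Hence v ∉ R, and Lemma 4 gives h(x) = (h(v),0) and h(x′) = (h(v),1).

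Therefore B ∈ Q(A). ∎

**Proposition 6.** Suppose that n ≥ 2 and n ∉ N(𝒞). There is a finite algebra $B_n\notin Q(A)$ with exactly n edges such that deleting any one edge leaves a subalgebra embeddable in Aⁿ.

*Proof.* Let $B_n$ be the subalgebra of Mⁿ generated by $\varepsilon_1,\dots,\varepsilon_n$. No operation has values in sort E. So these are its only edges, and deleting one leaves a subalgebra. Its vertices are $v_0=\alpha,v_1,\dots,v_n=\omega$. It violates (Pₙ), so it is not in Q(A).

Every element of sort Y is obtained from ι by running an n-program. No n-program is unanimous, so every such element has a non-accepting coordinate. Hence P = ∅.

Delete $\varepsilon_j$. The set $\{v_0,\dots,v_{j-1}\}$ is now closed, so Lemma 4 gives a homomorphism h from the remaining subalgebra to S. The map $x\mapsto\big((x(i),h(x))\big)_{i\in[n]}$ embeds that subalgebra in Aⁿ. ∎

## 4. Products, twists and one binary operation

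In this section A is an arbitrary finite algebra of the appropriate signature. We use three constructions.

**Product.** For a many-sorted algebra B, let ΠB have universe $\prod_X B_X$ and the following operations.

- For each sort X, $x\circ_X y$ is x with its X-coordinate replaced by that of y.
- For each operation $o:X_1\times\dots\times X_k\to X$, $\hat o(x_1,\dots,x_k)$ is $x_1$ with its X-coordinate replaced by $o(x_1[X_1],\dots,x_k[X_k])$. A constant gives a unary operation in the same way.

**Twist.** For a one-sorted algebra B, let $B^{\bowtie}$ be B × B with the extra operations

$$\neg(a,b)=(b,a),\qquad (a,b)\circ(c,d)=(a,d).$$

**One operation.** Let B have binary operations $o_1,\dots,o_r$, where r ≥ 1. We regard unary operations as binary ones with a dummy variable. Put m = r + 4. The groupoid $B^\#$ on $B\times\mathbb Z_m$ is given by

$$(a,i)*(b,j)=\big(\lambda_{ij}(a,b),\ \gamma(i,j)\big),$$

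where

$$\gamma(i,j)=\begin{cases}i+1&\text{if }j=i,\\0&\text{if }j=i+1,\\j&\text{otherwise,}\end{cases}\qquad
\lambda_{ij}(a,b)=\begin{cases}b&\text{if }(i,j)=(1,0),\\o_l(a,b)&\text{if }(i,j)=(2,3+l),\ 1\le l\le r,\\a&\text{otherwise.}\end{cases}$$

**Lemma 7.** Let T be any of these three constructions.

1. If B embeds in Aⁿ, where n ≥ 1, then TB embeds in (TA)ⁿ.
2. If TB ∈ Q(TA), then B ∈ Q(A).
3. If A is finitely q-based, then so is TA.

*Proof for the product.* The construction preserves products and embeddings, which gives part 1.

Write $x\sim_X y$ for $x\circ_X y=x$. In ΠB this says that x and y have the same X-coordinate. A homomorphism ΠB → ΠA preserves each $\sim_X$, so it acts coordinatewise by a homomorphism B → A. This gives part 2.

Because of the operations $\circ_X$, every subalgebra of ΠB is the product of its projections. So Q(ΠA) consists of the isomorphic copies of the algebras ΠB with B ∈ Q(A). An algebra H belongs to this class iff:

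- each $\sim_X$ is an equivalence relation;
- the operations $\hat o$ induce a many-sorted algebra B on the sets $H/{\sim_X}$;
- the natural map H → ΠB is an isomorphism;
- B satisfies the given finite basis of Q(A).

These conditions form one first-order sentence, which gives part 3.

*Proof for the twist.* Again products and embeddings are preserved, which gives part 1.

Let Reg(H) be the set of fixed points of ¬ in H. Then $\mathrm{Reg}(B^{\bowtie})$ is the diagonal copy of B, and homomorphisms preserve Reg. This gives part 2.

For x = (a,b) we have x ∘ ¬x = (a,a) and ¬x ∘ x = (b,b). Also (a,a) ∘ (b,b) = x. So every subalgebra of a twist is the twist of its diagonal. Hence $H\in Q(A^{\bowtie})$ iff Reg(H), with the original operations, is an algebra in Q(A) and

$$x\mapsto(x\circ\neg x,\ \neg x\circ x)$$

is an isomorphism of H onto $\mathrm{Reg}(H)^{\bowtie}$. This is the representation by regular elements from [17]. If A is finitely q-based, it is a first-order condition, which gives part 3.

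*Proof for one operation.* An embedding η: B → Aⁿ gives the embedding $(b,i)\mapsto\big((\eta(b)(k),i)\big)_{k\in[n]}$. This proves part 1.

Let x = (a,i) and y = (b,j). Then x ∗ x = (a,i+1) and x ∗ (x ∗ x) = (a,0). So each map $\kappa_k(x)=(a,k)$ is given by a term. The map γ(0,·) is the transposition (0 1), so

$$\operatorname{mix}(x,y):=\kappa_0(x)*(\kappa_0(x)*y)=(a,j).$$

Moreover:

- $\kappa_2(x)*\kappa_{3+l}(y)$ has first coordinate $o_l(a,b)$;
- $\kappa_1(x)*\operatorname{mix}(y,z)$ has first coordinate b if z has second coordinate 0, and a otherwise.

The first of these terms shows that a homomorphism $B^\#\to A^\#$ restricts on B × {0} to a homomorphism B → A. This proves part 2. We prove part 3 in three steps.

*Step 1: $Z=(\mathbb Z_m,\gamma)$ is primal*, that is, all finitary operations on it are term operations. Its unary term operations include the constants, the cycle i ↦ i+1, and the transposition γ(0,·). They also include γ(1,·), whose image has m−1 elements. These generate all unary maps. The operation γ is surjective and depends on both variables. By Słupecki's theorem [18], such an operation together with all unary maps generates all operations on a finite set of size at least 3.

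*Step 2: a term equivalence.* Let Â be the two-sorted algebra consisting of A, Z, and the operation

$$\operatorname{sel}:A\times A\times Z\to A,\qquad \operatorname{sel}(a,b,z)=\begin{cases}b&\text{if }z=0,\\a&\text{otherwise.}\end{cases}$$

The terms above compute $o_l$ and sel in the first coordinate, ∗ computes γ in the second, and mix combines coordinates. So every basic operation of ΠÂ is a term operation of $A^\#$.

Conversely, both coordinates of x ∗ y are Â-terms in a, b, i, j. For the first coordinate, use primality and nested applications of sel. So ∗ is a term operation of ΠÂ. By the product case, it now suffices to show that Â is finitely q-based.

*Step 3: a basis for Â.* Take a finite basis of Q(A). If A has no one-element subalgebra, add the sentence

$$o_1(x,x)=x\ \&\cdots\&\ o_r(x,x)=x\ \Rightarrow\ \text{false}.$$

The resulting finite set Γ defines the algebras embeddable in a power $A^I$ with I nonempty.

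By the theorems of Baker and Foster [3, V.4 and IV.7], the variety generated by the primal algebra Z is finitely based. Its members are, up to isomorphism, the algebras of continuous functions Ω → Z, where Ω is a possibly empty Stone space. Impose a finite basis of this variety on the second sort.

Let H be a model, with Stone space Ω. For a clopen set U ⊆ Ω, let $z_U$ be 0 on U and 1 elsewhere. Write $a=_Ub$ for $\operatorname{sel}(a,b,z_U)=a$. Impose the following further conditions.

- (i) If U = z⁻¹(0), then $\operatorname{sel}(a,b,z)=_U b$ and $\operatorname{sel}(a,b,z)=_{\Omega\setminus U}a$.
- (ii) Each $=_U$ is a congruence for $o_1,\dots,o_r$.
- (iii) The relation $=_{U\cup U'}$ is the intersection of $=_U$ and $=_{U'}$. The relation $=_\Omega$ is equality, and $=_\emptyset$ is total.
- (iv) If the premises of a sentence of Γ hold modulo $=_U$, so does its conclusion. Here "false" is read as U = ∅.

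By primality, the map $z\mapsto z_{z^{-1}(0)}$ and the Boolean operations on the elements $z_U$ are given by terms. So (i)–(iv) amount to finitely many quasi-identities. They hold in Â, where Ω is a single point.

Now suppose that H satisfies them. For p ∈ Ω, let $\equiv_p$ be the union of the relations $=_U$ with p ∈ U. By (ii) and (iii), this is a directed union of congruences. By (iv), the quotient of the first sort by $\equiv_p$ satisfies Γ. So this quotient has at least one homomorphism to A, and such homomorphisms separate its elements.

By (i), each of these homomorphisms, paired with z ↦ z(p), gives a homomorphism H → Â. These maps separate the second sort. If $a\equiv_p b$ for all p, then compactness and (iii) give a = b. So they also separate the first sort. Hence H ∈ Q(Â). ∎

## 5. Proof of Theorem 1

Take 𝒞 from Lemma 2 and A = M × S from Section 3. All operations of A have arity at most two. So for each B of this signature we can form the groupoid

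$$\Phi(B)=\big((\Pi B)^{\bowtie}\big)^\#.$$

Put G = Φ(A) and D = {((a,a),0) : a ∈ ΠA}. Both are computable from the index of W.

**(a) ⇒ (b).** Apply Lemma 2, Proposition 5 and Lemma 7(3).

**(b) ⇒ (c).** This is immediate.

**(c) ⇒ (a).** Suppose that W is infinite. Let Σ be any finite set of quasi-identities true in G, each with at most k variables, where k ≥ 1. By Lemma 2 there is an n > 2k outside N(𝒞). Let $B_n$ be as in Proposition 6. By Lemma 7(2), the finite groupoid $\Phi(B_n)$ is not in Q(G).

Each element of $\Phi(B_n)$ involves at most two edges of $B_n$. So any k elements lie in Φ(B′), where B′ is $B_n$ with one edge deleted. By Proposition 6 and Lemma 7(1), this subgroupoid belongs to Q(G). Hence $\Phi(B_n)$ satisfies Σ, and (c) fails.

**(b) ⇔ (d).** Write the elements of G as (x,i) with $x\in(\Pi A)^{\bowtie}$. By the term equivalence in the proof of Lemma 7, the following are term operations of G:

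$$\nu(x,i)=(\neg x,0),$$

$$\rho_1\big((x,i),(y,j)\big)=(x\circ\neg y,\ i-j),\qquad \rho_2\big((x,i),(y,j)\big)=(\neg x\circ y,\ 0).$$

For x = (a,b) and y = (c,d), we have x ∘ ¬y = (a,c) and ¬x ∘ y = (b,d). So for all p, q ∈ G,

$$p\in D\iff p=\nu(p),\qquad p=q\iff\rho_1(p,q),\rho_2(p,q)\in D.\tag{$*$}$$

Translate a formula φ to the equation τ(φ), namely φ ≈ ν(φ). Translate an equation φ ≈ ψ to the set of formulas ρ(φ ≈ ψ) = {ρ₁(φ,ψ), ρ₂(φ,ψ)}. The logic of a finite matrix is finitary. So (∗) says that our logic is algebraizable in the sense of Blok and Pigozzi [2], with equivalent quasivariety Q(G). The transfer of finite bases is standard, and goes as follows.

Suppose the logic has a finite calculus. Take the τ-images of its axioms and rules, the identities τρ(p ≈ p), and the quasi-identity τρ(p ≈ q) ⇒ p ≈ q. These hold in G. If a quasi-identity holds in G, its ρ-translation is derivable in the calculus. Applying τ to the derivation recovers the quasi-identity from our finite set.

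Conversely, suppose Q(G) has a finite basis. Add reflexivity, symmetry, transitivity and compatibility with ∗. For every quasi-identity of G, the conclusion is then derivable from the premises by substitution instances of these finitely many implications. Take their ρ-translations as axioms and rules, and add the rules p ⊢ ρτ(p) and ρτ(p) ⊢ p. By (∗), this finite calculus is sound and complete.

**(b) ⇔ (e).** This is Jackson's theorem [6]: a finite algebra of finite signature is finitely q-based iff its flat extension, with the operations ∧ and ▷, has a finite basis of identities. ∎
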